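\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,booktabs,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CP}{\mathbf{CP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mx}[1]{\|#1\|_{\max}}

\begin{document}

\title[The Sharp Exponent of the Maximum Growth Factor]{The Sharp Exponent of the Maximum Growth Factor in Gaussian Elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 65F05, 15A23.}

\begin{abstract}
This paper finds the leading term in the exponent of the maximum growth factor of Gaussian elimination, for both complete and rook pivoting. For complete pivoting on $n\times n$ real or complex matrices, the maximum growth factor is $n^{\frac18\log_2 n+O(\log\log n)}$. The best previous coefficients of $\log_2 n$ were $1/16$ from below (Shah and Urschel) and about $0.144$ from above (Bisain, Edelman, and Urschel). The same formula holds when the entries are confined to any fixed set with at least two elements, such as $\{0,1\}$ or $\{-1,1\}$.

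For rook pivoting we prove the upper bound $n^{\frac14\log_2 n+O(1)}$. This improves Foster's 1997 bound and shows that the coefficient $1/4$ in the lower bound of Shah and Urschel is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We first recall how the problem reached its present state. Definitions are collected in Subsection \ref{sub:technical}, and the earlier ideas on which we build are described in Subsection \ref{sub:related}.

\subsection{History of the Problem (Overview)}
How large can the entries of a matrix become during Gaussian elimination with complete pivoting? The question is as old as the rounding error analysis of the algorithm, and for most of that time the known examples and the known upper bounds were very far apart.

\noindent{\bf The 1960s:} Wilkinson \cite{wilkinson} bounded the growth factor by $2\sqrt n\,n^{\frac14\ln n}$. Nothing remotely this large was observed, and it was conjectured that growth for real matrices never exceeds $n$ (see \cite{cryer}, and \cite{EU} for the origins of the conjecture).

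\noindent{\bf The 1990s:} Gould \cite{gould} found a $13\times13$ counterexample in floating point arithmetic, and Edelman \cite{edelman} produced one in exact arithmetic. Foster \cite{foster} proved the upper bound $\frac32 n^{\frac34\ln n}$ for rook pivoting.

\noindent{\bf 2023--2025:} Edelman and Urschel \cite{EU} proved that the maximum growth factor for complete pivoting is at least $1.0045\,n$ for every $n>10$, and that the limit superior of its ratio to $n$ is at least $3.317$. For rook pivoting they obtained growth of order $n^{1.669}$. Bisain, Edelman, and Urschel \cite{BEU} then lowered Wilkinson's bound to $n^{0.2079\ln n+0.91}$.

\noindent{\bf The present:} After examples of order $n^{\log_{7/2}4}$ due to Fedorovskii (see the account in \cite{SU}), Shah and Urschel \cite{SU} showed in 2026 that worst-case growth is quasi-polynomial. They constructed matrices with growth $n^{(\frac1{16}-o(1))\log_2n}$ under complete pivoting and $n^{(\frac14-o(1))\log_2 n}$ under rook pivoting. For each strategy, the coefficients in the lower and upper bounds still differed by a factor of more than two.

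\subsection{Technical Background}\label{sub:technical}
We write $\lg$ for $\log_2$, and $\mx{A}$ for the largest modulus of an entry of $A$. The iterates of Gaussian elimination on an $n\times n$ matrix $A$ are $A^{(1)}=A$ and
$$a^{(k+1)}_{i,j}=a^{(k)}_{i,j}-\frac{a^{(k)}_{i,k}\,a^{(k)}_{k,j}}{a^{(k)}_{k,k}},\qquad i,j>k,$$
where $A^{(k)}=(a^{(k)}_{i,j})_{i,j\ge k}$ and $a^{(k)}_{k,k}$ is the $k^{th}$ pivot. The growth factor is
$$g(A)=\max_k\mx{A^{(k)}}\big/\mx{A}.$$
It governs the backward error of the algorithm \cite[Chapter 9]{higham}.

We use the notation of \cite{EU}. For $S\subset\C$, the set $\CP_n(S)$ consists of the non-singular matrices in $S^{n\times n}$ in which every pivot is an entry of largest modulus of its iterate. For $\RP_n(S)$, each pivot need only have largest modulus in its own row and column of the iterate. These are the matrices on which complete and rook pivoting, respectively, need no interchanges. The supremum of $g$ over a set $\mathbf X$ is written $g[\mathbf X]$. Replacing $A$ by $(\mx{A}I)\oplus A$ will be called \emph{padding}. It increases the order and preserves $g(A)$, $\mx A$, and either pivoting condition.

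Besides Hadamard's determinant inequality and the Cauchy--Binet formula, we use four classical facts.
\begin{enumerate}[(F1)]
\item (Hoeffding \cite{hoeffding}.) If $x\in\R^m$, $\|x\|_2\le w$, and $\epsilon_1,\dots,\epsilon_m$ are independent uniform signs, then $\Pr\big(|\sum_i\epsilon_ix_i|>\kappa w\big)\le2e^{-\kappa^2/2}$ for all $\kappa>0$.
\item For $x\ge1$, some Hadamard matrix has order in $[x,x+O(x^{3/4})]$. Indeed, $2(p+1)$ is such an order for every odd prime $p$ (Paley \cite{paley}), and the gap after a prime $p$ is $O(p^{3/4})$ (Ingham \cite{ingham}).
\item (Eckart--Young \cite{EY}.) If $X$ has singular values $\sigma_1\ge\sigma_2\ge\cdots$ and $X-Y$ has rank at most $j$, then $\sum_{i>j}\sigma_i^2\le\|Y\|_F^2$.
\item (Tomi\'c--Weyl \cite[4.B.2]{MOA}.) If $x,y\in\R^N$ are non-increasing and $\sum_{i\le l}x_i\le\sum_{i\le l}y_i$ for all $l$, then $\sum_if(x_i)\le\sum_if(y_i)$ for every non-decreasing convex function $f$.
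\end{enumerate}

\subsection{Related Work}\label{sub:related}
Wilkinson's bound comes from applying Hadamard's inequality to each iterate. Bisain, Edelman, and Urschel \cite{BEU} improved it by observing that an iterate is a low-rank perturbation of a sub-matrix of any earlier one, and proving a version of Hadamard's inequality for such perturbations. Our upper bounds start from their observation. The difference is that we compare an iterate with all earlier iterates at once, using a different one for each singular value.

The closest work on lower bounds is that of Shah and Urschel \cite{SU}. They enlarge a matrix using a top-left block with large pivots, and for complete pivoting they obtain those pivots from an orthogonal matrix whose existence is shown probabilistically. We follow the same general plan with a different block. Ours is a large multiple of the identity, created from small entries in $o(n)$ preliminary steps. We also flatten matrices with a randomly signed Hadamard matrix, a standard device (see, e.g., \cite{AC}). The gadgets that convert a matrix into one with restricted entries are due to Edelman and Urschel \cite[Section 3]{EU}. For small $n$, which we do not treat, see \cite{CEU,EU}.

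\subsection{Contributions of this paper}
Our main result closes the gap in the leading coefficient for complete pivoting, by improving both bounds.

\begin{theorem}\label{thm:cp}
As $n\to\infty$,
$$n^{\frac18\lg n-\frac12\lg\lg n-O(1)}\le g\big[\CP_n(\R)\big]\le g\big[\CP_n(\C)\big]\le n^{\frac18\lg n+\frac14\lg\lg n+O(1)}.$$
\end{theorem}

The lower bound comes from gaining a factor of roughly $m^{1/4}$ each time the order $m$ is doubled. The upper bound shows that, on average, a doubling cannot gain more.

The coefficient $1/8$ survives any non-trivial restriction on the entries.

\begin{theorem}\label{thm:restrict}
For every fixed $S\subset\C$ with at least two elements,
$$g\big[\CP_n(S)\big]=n^{\frac18\lg n+O(\lg\lg n)}.$$
\end{theorem}

The general reduction of \cite{EU} squares the dimension, and combined with Theorem \ref{thm:cp} it would give only the coefficient $1/32$.

We also settle the coefficient for rook pivoting.

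\begin{theorem}\label{thm:rp}
As $n\to\infty$,
$$n^{\frac14\lg n-\frac12\lg\lg n-O(1)}\le g\big[\RP_n(\R)\big]\le g\big[\RP_n(\C)\big]\le n^{\frac14\lg n+O(1)}.$$
\end{theorem}

The new part of Theorem \ref{thm:rp} is the upper bound. The lower bound with coefficient $1/4$ is due to Shah and Urschel \cite{SU}, and we include a short proof only to record an error term. Together, Theorems \ref{thm:cp} and \ref{thm:rp} give $g[\RP_n(\R)]=g[\CP_n(\R)]^{2+o(1)}$.

\begin{table}[t]
\caption{Coefficient of $\lg n$ in the exponent of the maximum growth factor.}\label{tab:summary}
\begin{tabular}{lccc}
\toprule
Pivoting & Previous lower bound & Previous upper bound & True value\\
\midrule
Complete & $1/16$ \cite{SU} & $\approx0.144$ \cite{BEU} & $\mathbf{1/8}$\\
Rook & $1/4$ \cite{SU} & $\approx0.520$ \cite{foster} & $\mathbf{1/4}$\\
\bottomrule
\end{tabular}
\end{table}

Table \ref{tab:summary} compares these results with earlier ones. All three theorems are asymptotic. We have not optimized the constants, and the bounds improve on \cite{BEU,EU} only for very large $n$. Whether the $\lg\lg n$ terms can be removed remains open.

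\subsection{Remainder of Paper}
Section \ref{sec:seed} contains the key lemma behind our construction. Section \ref{sec:lower} uses it to prove the lower bound for complete pivoting, and Section \ref{sec:upper} proves the matching upper bound. Section \ref{sec:constrain} treats restricted entries, and Section \ref{sec:rook} treats rook pivoting.

\section{Key Lemma: Small Entries Can Grow a Large Identity}\label{sec:seed}

A multiple of the identity is an ideal pivot block, since eliminating it leaves the neighboring rows and columns untouched. However, its diagonal entries are as large as its pivots, so placing it in the input matrix gains nothing. The following lemma creates such a block during the elimination, from entries that are smaller by a factor of order $r$. We will use it with $m\approx r^4$, so that the $r^3$ steps it costs are negligible compared with $m$.

\begin{lemma}\label{lm:seed}
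Let $r\ge200$ and $1\le m\le r^4$ be integers, and set $s=r^3$ and $\rho=r^3(r+3)$. There is a matrix $Z\in\CP_{s+m}(\Z)$ such that $\mx Z=3r^3$, every pivot of $Z$ is at least $3r^3$, and $Z^{(s+1)}=\rho I_m$.
\end{lemma}

\begin{proof}
We arrange for step $j$ to add $r\,v_jv_j^T$ to the remaining matrix, where $v_j$ is a vector of signs. All diagonal entries then rise together, while the contributions off the diagonal mostly cancel.

Let $N=s+m\le2r^4$. We claim that there are $v_1,\dots,v_s\in\{-1,1\}^N$ with
\begin{equation}\label{eq:signs}
\bigg|\sum_{t=j}^{j'}v_t(a)v_t(b)\bigg|\le r^2\qquad\text{for all }a\ne b\text{ and }1\le j\le j'\le s.
\end{equation}
For independent uniform signs, each sum in \eqref{eq:signs} consists of at most $r^3$ independent uniform signs. By (F1), it violates the bound with probability at most $2e^{-r/2}$. There are at most $N^2s^2\le4r^{14}$ sums, and $8r^{14}e^{-r/2}<1$ for $r\ge200$. This proves the claim.

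Let $\pi_j=3r^3+(j-1)r$, so that $\pi_{s+1}=\rho$. For $a\ne b$, define the integers
$$w_{a,b}=\begin{cases} r^2\,v_b(a)& \text{if } b<a\text{ and }b\le s,\\ -(\pi_a/r)\,v_a(b)&\text{if } a<b\text{ and }a\le s,\\ 0&\text{if } a,b>s.\end{cases}$$
For $j=1,\dots,s+1$, define $Z^{(j)}=(z^{(j)}_{a,b})_{j\le a,b\le N}$ by
$$z^{(j)}_{a,a}=\pi_j,\qquad z^{(j)}_{a,b}=w_{a,b}-r\sum_{t=j}^{\min\{a-1,\,b-1,\,s\}}v_t(a)v_t(b)\quad(a\ne b),$$
where an empty sum is zero.

These matrices are the iterates of $Z:=Z^{(1)}$. Indeed, for $j\le s$ and $a,b>j$, we have $z^{(j)}_{a,j}=r^2v_j(a)$ and $z^{(j)}_{j,b}=-(\pi_j/r)v_j(b)$. Therefore
$$z^{(j)}_{a,b}-\frac{z^{(j)}_{a,j}\,z^{(j)}_{j,b}}{z^{(j)}_{j,j}}=z^{(j)}_{a,b}+r\,v_j(a)v_j(b)=z^{(j+1)}_{a,b},$$
both for $a=b$ and for $a\ne b$. From the definition, $Z^{(s+1)}=\rho I_m$.

Finally, $|w_{a,b}|\le r^3+3r^2\le2r^3$. By \eqref{eq:signs}, every off-diagonal entry of every $Z^{(j)}$ has modulus at most $3r^3=\pi_1\le\pi_j$. Hence $Z$ is completely pivoted and $\mx Z=3r^3$.
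\end{proof}

\section{Lower Bounds for Complete Pivoting}\label{sec:lower}

In this section we realize a given completely pivoted matrix $T$ as an iterate of a matrix of about twice the order with much smaller entries. We first write a multiple of $T$ as a sum of rank-one matrices with controlled factors and partial sums (Lemma \ref{lm:flat}). We then add these terms one at a time, using the pivots supplied by Lemma \ref{lm:seed} (Lemma \ref{lm:double}). Iterating gives the lower bound (Proposition \ref{prop:lower}).

\begin{lemma}\label{lm:flat}
Let $m\ge2$ be the order of a Hadamard matrix, let $T\in\R^{m\times m}$, and set $\kappa=\lceil4\sqrt{\ln m}\rceil$ and $\mu=\kappa\mx T$. There is a Hadamard matrix $Q$, with columns $q_1,\dots,q_m$, such that
$$\mx{TQ}\le\mu\sqrt m\qquad\text{and}\qquad\bigg\|T\sum_{t=1}^jq_tq_t^T\bigg\|_{\max}\le\mu m\quad\text{for }j=1,\dots,m.$$
\end{lemma}

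\begin{proof}
Let $H$ be a Hadamard matrix with columns $h_1,\dots,h_m$. Take $Q=DH$, where $D$ is diagonal with independent uniform signs $\epsilon_1,\dots,\epsilon_m$. Then $(TQ)_{a,b}=\sum_c\epsilon_cT_{a,c}H_{c,b}$, and the coefficients of the $\epsilon_c$ have Euclidean norm at most $\sqrt m\,\mx T$.

The matrix $G_j=\sum_{t\le j}h_th_t^T$ is $m$ times an orthogonal projection, so its columns have norm at most $m$. We have $\sum_{t\le j}q_tq_t^T=DG_jD$ and
$$\big|(TDG_jD)_{a,b}\big|=\Big|\sum_c\epsilon_c\,T_{a,c}(G_j)_{c,b}\Big|.$$
Here the coefficients have norm at most $m\mx T$. By (F1), the probability that any of the $m^2+m^3$ required inequalities fails is at most $4m^3e^{-\kappa^2/2}\le4m^{-5}<1$.
\end{proof}

\begin{lemma}\label{lm:double}
Let $m\ge200^4$ be the order of a Hadamard matrix, and let $r=\lceil m^{1/4}\rceil$. For every $T\in\CP_m(\Z)$ there is a matrix $A\in\CP_{2m+r^3}(\Z)$ with
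$$g(A)\ge\frac{m^{1/4}}{20\sqrt{\ln m}}\;g(T)\qquad\text{and}\qquad\mx A\le m\mx T.$$
\end{lemma}

\begin{proof}
Take $Z,s,\rho$ from Lemma \ref{lm:seed} and $Q,\kappa,\mu$ from Lemma \ref{lm:flat}, and note that $\mu$ is an integer. Partition $Z$ after its first $s$ rows and columns, and define
$$A=\begin{pmatrix}\mu Z_{11}&\mu Z_{12}&0\\ \mu Z_{21}&\mu Z_{22}&r^3\mu\,Q^T\\ 0&-r\,TQ&0\end{pmatrix},$$
with diagonal blocks of orders $s$, $m$, $m$. Since $\sqrt m\le r^2$, the blocks $r^3\mu Q^T$ and $-rTQ$ have entries of modulus at most $r^3\mu$. Thus $\mx A=3r^3\mu$. We check complete pivoting in three stages.

In the first $s$ steps, the pivot row and column vanish in the third block. These steps therefore act only on $\mu Z$. Each pivot is at least $3r^3\mu$ and is largest in the current iterate of $\mu Z$, so it is largest in the current iterate of $A$. We arrive at
$$A^{(s+1)}=\begin{pmatrix}\mu\rho I_m&r^3\mu\,Q^T\\-r\,TQ&0\end{pmatrix}.$$

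In the next $m$ steps, every pivot equals $\mu\rho$ and only the lower right block changes. After $j$ of these steps, that block equals
$$\frac{r^4}{\rho}\;T\sum_{t=1}^jq_tq_t^T.$$
Since $m\le r^4\le\rho$, Lemma \ref{lm:flat} bounds its entries by $\mu m\le\mu\rho$. The remaining entries of the two off-diagonal blocks are at most $r^3\mu\le\mu\rho$. So these pivots are also largest in their iterates.

Since $QQ^T=mI$, we are left with $A^{(s+m+1)}=\frac{rm}{r+3}\,T$, which is completely pivoted by hypothesis. Hence $A\in\CP_{2m+s}(\Z)$, and
$$g(A)\ge\frac{rm}{r+3}\cdot\frac{g(T)\mx T}{3r^3\kappa\mx T}=\frac{m}{3r^2(r+3)\kappa}\;g(T).$$
For $m\ge200^4$ we have $3r^2(r+3)\le4m^{3/4}$, $\kappa\le5\sqrt{\ln m}$, and $20\sqrt{\ln m}\le m^{1/4}$. These give the bound on $g(A)$, and also $3r^3\kappa\le m$, which gives the bound on $\mx A$.
\end{proof}

We keep track of the size of the integer entries for use in Section \ref{sec:constrain}.

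\begin{proposition}\label{prop:lower}
For all sufficiently large $n$ there is a matrix $T\in\CP_n(\Z)$ with
$$\lg g(T)\ge\tfrac18\lg^2n-\tfrac12\lg n\,\lg\lg n-O(\lg n)\qquad\text{and}\qquad\lg\mx T=O(\lg^2n).$$
\end{proposition}

\begin{proof}
Fix a Hadamard order $m_0\ge200^4$ and let $T_0=I_{m_0}$. Given $T_i\in\CP_{m_i}(\Z)$, apply Lemma \ref{lm:double}. Pad the result to the least Hadamard order $m_{i+1}\ge2m_i+\lceil m_i^{1/4}\rceil^3$, and call the padded matrix $T_{i+1}$. By (F2),
$$2m_i\le m_{i+1}\le2m_i\big(1+O(m_i^{-1/4})\big).$$
The left inequality gives $m_i\ge2^i$, so $\sum_im_i^{-1/4}$ converges. The right inequality then gives $\lg m_i=i+O(1)$. Consequently,
$$\lg g(T_\ell)\ge\sum_{i=0}^{\ell-1}\Big(\frac i4-\frac12\lg(i+1)-O(1)\Big)\ge\frac{\ell^2}8-\frac{\ell}{2}\lg\ell-O(\ell),$$
and $\lg\mx{T_\ell}\le\sum_{i<\ell}\lg m_i=O(\ell^2)$. Given $n$, choose $\ell$ with $m_\ell\le n<m_{\ell+1}$, so that $\ell=\lg n+O(1)$, and pad $T_\ell$ to order $n$.
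\end{proof}

\section{Upper Bounds for Complete Pivoting}\label{sec:upper}

Here it is convenient to number the pivots from the end. For $B\in\CP_N(\C)$, let $B_k=B^{(N-k+1)}$ be the iterate of order $k$, and let $p_k=\mx{B_k}$ be the modulus of its pivot. Then $|\det B_k|=p_1\cdots p_k$ and $p_k\le2p_{k+1}$. Our first lemma bounds the product of the last $k$ pivots, essentially by the product of the $k$ pivots before them.

\begin{lemma}\label{lm:det}
If $B\in\CP_N(\C)$ and $1\le s\le k\le N/2$, then
$$\prod_{j=1}^kp_j\le\bigg(\frac k{\sqrt s}\bigg)^kp_k^{\,s}\prod_{j=k+1}^{2k-s}p_j.$$
\end{lemma}

\begin{proof}
Let $\sigma_1\ge\dots\ge\sigma_k$ be the singular values of $B_k$. For $0\le j<k$, the matrix $B_k$ is obtained from the trailing $k\times k$ block of $B_{k+j}$ by $j$ rank-one updates. That block has Frobenius norm at most $kp_{k+j}$, so (F3) gives
$$\sum_{i>j}\sigma_i^2\le k^2p_{k+j}^2.$$
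For $j=0$, this and the arithmetic--geometric mean inequality give $\sigma_1\cdots\sigma_s\le(kp_k/\sqrt s)^s$. For $1\le j\le k-s$, it gives $\sigma_{j+s}\le kp_{k+j}/\sqrt s$. Multiplying these bounds proves the lemma.
\end{proof}

The pivots need not be monotone, so some care is needed to turn Lemma \ref{lm:det} into a bound on $p_1$. We compare them with a model sequence, lowered until its partial products first touch those of the pivots. The same comparison will serve for rook pivoting.

Given a non-decreasing sequence $c(1),c(2),\dots$ with $c(1)\ge1$, define
\begin{equation}\label{eq:h}
h(1)=1,\quad h(2)=c(1),\quad h(2i-1)=h(2i)=h(i)\sqrt{c(i)}\quad\text{for }i\ge2.
\end{equation}
By induction, $h$ is non-decreasing. With $\ell=\lceil\lg n\rceil$, it follows that
\begin{equation}\label{eq:hbound}
h(2n)\le h(2^{\ell+1})=c(1)\prod_{i=1}^{\ell}\sqrt{c(2^i)}.
\end{equation}

\begin{lemma}\label{lm:compare}
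For any positive numbers $p_1,\dots,p_N$, there are $M\ge p_1$ and $k\in\{1,\dots,N\}$ such that the sequence $\bar p_j=M/h(j)$, $j\ge1$, satisfies
\begin{enumerate}[(i)]
\item $p_k\ge\bar p_k$,
\item $\prod_{j=k+1}^lp_j\le\prod_{j=k+1}^l\bar p_j$ for all $k\le l\le N$,
\item $\prod_{j=1}^kp_j=\prod_{i=1}^kc(i)\cdot\prod_{j=k+1}^{2k}\bar p_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the maximum of $\big(\prod_{j\le l}p_jh(j)\big)^{1/l}$ over $1\le l\le N$, and let $k$ attain it. Taking $l=1$ shows $M\ge p_1$. We have $\prod_{j\le l}p_j\le\prod_{j\le l}\bar p_j$ for $0\le l\le N$, with equality at $l=k$. This gives (i) and (ii).

By \eqref{eq:h}, $h(2i-1)h(2i)=h(i)^2c(i)$ for all $i\ge1$. Multiplying over $i\le k$ gives $\prod_{j=k+1}^{2k}h(j)=\prod_{i=1}^kh(i)c(i)$. Together with the equality at $l=k$, this is (iii).
\end{proof}

\begin{proposition}\label{prop:upper}
For every $n$, with $\ell=\lceil\lg n\rceil$,
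$$g\big[\CP_n(\C)\big]\le\big((\ell+1)!\big)^{1/4}\;2^{(\ell^2+29\ell)/8+7}.$$
\end{proposition}

\begin{proof}
Let $c(i)=2^7\sqrt{i\lg(2i)}$. The stated bound equals the right side of \eqref{eq:hbound}, so it suffices to show that $g(A)\le h(2n)$ for every $A\in\CP_n(\C)$ with $\mx A=1$.

Take the leading principal sub-matrix of $A$ that ends at a pivot of largest modulus, and pad it to a matrix $B\in\CP_{2n}(\C)$. Then $p_1=g(A)$, and $p_j=1$ for $j>n$. Apply Lemma \ref{lm:compare} with $N=2n$. If $k>n$, then (i) gives $g(A)\le M\le h(k)\le h(2n)$, as required.

Suppose instead that $k\le n$. We derive a contradiction. By (ii), $p_k\le2p_{k+1}\le2\bar p_{k+1}$. Combining (iii), Lemma \ref{lm:det}, and (ii), we find that for every $1\le s\le k$,
$$\prod_{i=1}^kc(i)\cdot\prod_{j=k+1}^{2k}\bar p_j\le\bigg(\frac k{\sqrt s}\bigg)^k(2\bar p_{k+1})^s\prod_{j=k+1}^{2k-s}\bar p_j.$$
The sequence $\bar p_j$ is non-increasing. Also $\bar p_{k+1}/\bar p_{2k}\le\sqrt{c(k)}$, which is trivial for $k=1$ and follows from \eqref{eq:h} for $k\ge2$. Hence
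\begin{equation}\label{eq:contra}
\prod_{i=1}^kc(i)\le\bigg(\frac k{\sqrt s}\bigg)^k\Big(2\sqrt{c(k)}\Big)^s.
\end{equation}

Choose $s=\lceil k/\lg(2k)\rceil$. Since $1\le\lg(2k)\le k$, we have $s\le k$, $s\le2k/\lg(2k)$, and $c(k)\le2^7k$. Therefore
$$\Big(2\sqrt{c(k)}\Big)^s\le2^{9s/2}\,k^{s/2}\le2^{9k/2}\,2^k,$$
and the right side of \eqref{eq:contra} is at most $\big(2^{11/2}\sqrt{k\lg(2k)}\big)^k$.

On the other hand, $\lg(2i)/i$ is non-increasing on the positive integers, so $c(i)\ge2^7(i/k)\sqrt{k\lg(2k)}$ for $i\le k$. Since $k!\ge(k/e)^k$, the left side of \eqref{eq:contra} is at least $\big(2^7e^{-1}\sqrt{k\lg(2k)}\big)^k$. This is impossible, because $2^7/e>47>2^{11/2}$.
\end{proof}

\begin{theorem}[Restatement of Theorem \ref{thm:cp}]
As $n\to\infty$,
$$n^{\frac18\lg n-\frac12\lg\lg n-O(1)}\le g\big[\CP_n(\R)\big]\le g\big[\CP_n(\C)\big]\le n^{\frac18\lg n+\frac14\lg\lg n+O(1)}.$$
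\end{theorem}

\begin{proof}
Combine Propositions \ref{prop:lower} and \ref{prop:upper}, using $\lg\big((\ell+1)!\big)=\ell\lg\ell+O(\ell)$.
\end{proof}

\section{Growth with Restricted Entries}\label{sec:constrain}

Edelman and Urschel \cite[Section 3]{EU} encode an $m\times m$ real matrix in a binary matrix of order $O(m^2)$. The quadratic cost arises because each entry has to be approximated to $O(m)$ bits. The matrices of Proposition \ref{prop:lower} are given exactly by $O(\lg^2m)$ bits per entry, so the same encoding becomes almost free. The next lemma is their construction, stated for integer input.

\begin{lemma}\label{lm:binary}
Let $T\in\CP_m(\Z)$ with $2^{b-1}\le\mx T<2^b$, where $b$ is an integer. There is a matrix $G\in\CP_{4(b+1)m}(\{0,1\})$ with $g(G)\ge g(T)/2$.
\end{lemma}

\begin{proof}
We pass first to entries in $\{0,\frac12,1\}$, and then to entries in $\{0,1\}$.

Each entry $x$ of $2^{-b}T$ has $\lceil x\rceil\in\{0,1\}$, and $\lceil x\rceil-x\in[0,1)$ is a multiple of $2^{-b}$. Hence $2^{-b}T=R_0-\sum_{k=1}^b2^{-k}R_k$ for some $R_0,\dots,R_b\in\{0,1\}^{m\times m}$. Let
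$$E=\begin{pmatrix}I&&&&\frac12I\\ \frac12I&I&&&\frac12I\\ \vdots&\ddots&\ddots&&\vdots\\ \frac12I&\cdots&\frac12I&I&\frac12I\\ R_1&\cdots&R_{b-1}&R_b&R_0\end{pmatrix},$$
a matrix of order $(b+1)m$. Its first $bm$ pivots equal $1$, and each of these steps changes a single column, lying in the last block column. After $km$ steps, the corner block is $R_0-\sum_{l\le k}2^{-l}R_l$ and the blocks remaining above it are $2^{-k-1}I$. Between steps $km$ and $(k+1)m$, each entry has the value it takes at one of those two times. So all entries stay in $[-1,1]$, and $E^{(bm+1)}=2^{-b}T$. Thus $E$ is completely pivoted.

Now write $E=Y-\frac12X$ with $X$ and $Y$ binary, and let
$$K=\begin{pmatrix}1&1&0\\1&0&1\\0&1&1\end{pmatrix},\qquad e_3=\begin{pmatrix}0\\0\\1\end{pmatrix},\qquad G=\begin{pmatrix}I\otimes K&I\otimes e_3\\X\otimes e_3^T&Y\end{pmatrix},$$
where $I$ has order $(b+1)m$. The $t^{th}$ copy of $K$ is eliminated with pivots $1,-1,2$, and the third of these steps replaces column $t$ of $Y$ by column $t$ of $E$. Throughout, the only entry of modulus above $1$ is the entry $2$, which is the pivot as soon as it appears. Hence $G$ is completely pivoted and has $E$, and therefore $2^{-b}T$, among its iterates. Since $\mx G=1$, we get $g(G)\ge2^{-b}\mx T\,g(T)\ge g(T)/2$.
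\end{proof}

\begin{theorem}[Restatement of Theorem \ref{thm:restrict}]
For every fixed $S\subset\C$ with at least two elements, $g\big[\CP_n(S)\big]=n^{\frac18\lg n+O(\lg\lg n)}$.
\end{theorem}

\begin{proof}
The upper bound follows from Theorem \ref{thm:cp}. For the lower bound, apply Lemma \ref{lm:binary} to the matrix of order $m$ from Proposition \ref{prop:lower}. The resulting binary matrix has order at most $Cm\lg^2m$, for an absolute constant $C\ge1$. Take $m=\lfloor(n-1)/(C\lg^2n)\rfloor$, so that $\lg m=\lg n-2\lg\lg n+O(1)$. After padding, we obtain $G\in\CP_{n-1}(\{0,1\})$ with
$$\lg g(G)\ge\tfrac18\lg^2n-\lg n\,\lg\lg n-O(\lg n).$$
Choose distinct $\alpha,\beta\in S$ with $|\alpha|\le|\beta|$. As in \cite{EU}, form
$$A=\begin{pmatrix}\beta&\beta\mathbf 1^T\\ \beta\mathbf 1&\beta\mathbf 1\mathbf 1^T+(\alpha-\beta)G\end{pmatrix}.$$
Its entries lie in $\{\alpha,\beta\}$, and $A^{(2)}=(\alpha-\beta)G$. So $A\in\CP_n(S)$ and $g(A)\ge g(G)\,|\alpha-\beta|/|\beta|$.
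\end{proof}

\section{The Exponent for Rook Pivoting}\label{sec:rook}

Under rook pivoting a pivot no longer bounds its whole iterate, so the proof of Lemma \ref{lm:det} does not apply. It does still bound its own rank-one update. This is enough to control the product of any $k$ pivots by the remaining ones, regardless of the order in which they occur.

\begin{lemma}\label{lm:rookdet}
Let $A\in\RP_n(\C)$ have $\mx A=1$ and pivots $d_1,\dots,d_n$. For every $J\subset\{1,\dots,n\}$ of size $k\ge1$ and every $t>0$,
$$\prod_{j\in J}|d_j|\le(kt)^k\Big(1+\frac1t\Big)^k\prod_{j\notin J}\Big(1+\frac{|d_j|}t\Big).$$
\end{lemma}

\begin{proof}
Write $A=LDU$, where $D=\operatorname{diag}(d_1,\dots,d_n)$ and $L$, $U$ are unit lower and upper triangular. Rook pivoting gives $\mx L=\mx U=1$. Restricting to the rows and columns in $J$, we have
$$L_{J,J}D_{J,J}U_{J,J}=A_{J,J}-\sum_{j\notin J}d_j\,L_{J,j}U_{j,J}.$$
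The left side has determinant $\prod_{j\in J}d_j$.

On the right, write $A_{J,J}$ as a sum of $k$ rank-one matrices, one for each row. The right side then takes the form $X\Delta Y^T$, where $X$ and $Y$ are $k\times n$ with entries of modulus at most $1$, and $\Delta$ is diagonal. The moduli $w_1,\dots,w_n$ of the diagonal entries of $\Delta$ consist of $k$ ones and the $|d_j|$ with $j\notin J$. By Hadamard's inequality, every $k\times k$ minor of $X$ or $Y$ has modulus at most $k^{k/2}$. The Cauchy--Binet formula now gives
$$\prod_{j\in J}|d_j|\le k^k\sum_{|P|=k}\;\prod_{i\in P}w_i\le(kt)^k\prod_{i=1}^n\Big(1+\frac{w_i}t\Big).\qedhere$$
\end{proof}

\begin{proposition}\label{prop:rookupper}
For every $n$, with $\ell=\lceil\lg n\rceil$,
$$g\big[\RP_n(\C)\big]\le n\;2^{(\ell^2+15\ell)/4+7}.$$
\end{proposition}

\begin{proof}
Let $c(i)=2^7i$. By \eqref{eq:hbound}, it suffices to show that $g(A)\le n\,h(2n)$ for every $A\in\RP_n(\C)$ with $\mx A=1$.

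This time we sort the pivots by size. Let $p_1\ge\dots\ge p_{2n}$ list $|d_1|,\dots,|d_n|$ together with $n$ additional ones. The entries of $A^{(m)}$ are $\sum_{j\ge m}d_jL_{a,j}U_{j,b}$, so $g(A)\le np_1$. Apply Lemma \ref{lm:compare} with $N=2n$. If $p_k\le1$, then (i) gives $p_1\le M\le h(k)\le h(2n)$, as required.

Suppose instead that $p_k>1$. Then $k\le n$, and $p_1,\dots,p_k$ are moduli of pivots of $A$. The list $p_{k+1},\dots,p_{2n}$ contains the moduli of the other pivots and at least $k$ additional ones. By Lemma \ref{lm:rookdet},
$$\prod_{j=1}^kp_j\le(kt)^k\prod_{j=k+1}^{2n}\Big(1+\frac{p_j}t\Big)\le(kt)^k\prod_{j>k}\Big(1+\frac{\bar p_j}t\Big).$$
The second inequality follows from (ii) and (F4), applied to the sequences $\ln p_j$ and $\ln\bar p_j$, $k<j\le2n$, with $f(x)=\ln(1+e^x/t)$.

Take $t=\bar p_{2k}$. For $k<j\le2k$ we have $t+\bar p_j\le2\bar p_j$. For $j>2k$ we use $1+x\le e^x$. Together with (iii), this gives
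\begin{equation}\label{eq:rookcontra}
\prod_{i=1}^kc(i)\le(2k)^k\exp\bigg(\sum_{j>2k}\frac{h(2k)}{h(j)}\bigg).
\end{equation}
By \eqref{eq:h}, $h(j)\ge8\,h(\lceil j/2\rceil)$ for $j\ge3$. By induction on $i\ge1$, it follows that $h(j)\ge8^{i-1}h(2k)$ whenever $2^ik<j\le2^{i+1}k$. The sum in \eqref{eq:rookcontra} is therefore at most $\sum_{i\ge1}2^ik\,8^{1-i}=8k/3$.

The left side of \eqref{eq:rookcontra} equals $2^{7k}k!\ge(2^7k/e)^k$. So \eqref{eq:rookcontra} would force $2^7/e\le2e^{8/3}$. This is false, since $2^7/e>47$ and $2e^{8/3}<29$.
\end{proof}

\begin{theorem}[Restatement of Theorem \ref{thm:rp}]
As $n\to\infty$,
$$n^{\frac14\lg n-\frac12\lg\lg n-O(1)}\le g\big[\RP_n(\R)\big]\le g\big[\RP_n(\C)\big]\le n^{\frac14\lg n+O(1)}.$$
\end{theorem}

\begin{proof}
The upper bound follows from Proposition \ref{prop:rookupper}. For the lower bound, whose leading term is that of \cite{SU}, let $m=2^i\ge2$ and $T\in\RP_m(\R)$. With $Q,\kappa,\mu$ from Lemma \ref{lm:flat}, set
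$$A=\begin{pmatrix}\mu I&\mu Q^T\\-TQ/\sqrt m&0\end{pmatrix}.$$
Then $\mx A=\mu$. The first $m$ pivots equal $\mu$, and these steps change only the lower right block, so they satisfy the rook condition. They leave $A^{(m+1)}=\sqrt m\,T$. Hence $A\in\RP_{2m}(\R)$ and $g(A)\ge\sqrt m\,g(T)/\kappa$, where $\kappa=O(\sqrt i)$.

Iterating from $T=I_2$ gives a matrix of order $2^\ell$ with $\lg g\ge\frac14\ell^2-\frac12\ell\lg\ell-O(\ell)$. Take $\ell=\lfloor\lg n\rfloor$ and pad to order $n$.
\end{proof}

\end{document}
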